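\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Lie}{{\rm Lie}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\gr}{{\rm gr}}
\newcommand{\ad}{{\rm ad}}
\newcommand{\Fil}{{\rm Fil}}
\newcommand{\rC}{{\rm C}}
\newcommand{\rD}{{\rm D}}
\newcommand{\rH}{{\rm H}}
\newcommand{\rM}{{\rm M}}
\newcommand{\fe}{\mathfrak e}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
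\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ft}{\mathfrak t}
\newcommand{\lra}{\longrightarrow}

\title{Motivic fundamental group of $E-E[N]$:\\ double shuffle relations, freeness, and modular manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
Let $G$ be a finite subgroup of an elliptic curve $E$. We prove that the depth-graded Galois action on the unipotent fundamental group of $E-G$, in the Hodge or the $l$-adic realization, satisfies both shuffle relations in every depth. For curves with complex multiplication by ${\cal O}_K$ this gives, for all $m$, the map from the modular complex of $\GL_m({\cal O}_K)$ that Goncharov asked for. It was known for $m\leq 2$.

The identity behind the proof also controls the relations in the Galois Lie algebra. If $E$ has complex multiplication by $\Z[i]$ or $\Z[\sqrt{-2}]$, the Galois Lie algebra of $E-E[2^k]$ is free for every $k\geq 1$. For an arbitrary $E$ it has cohomological dimension at most two. There is an analog for $\Gm-\mu_N$ at every even level $N$.

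For the once-punctured universal elliptic curve, symmetric squares of cusp forms give cubic relations between the depth-graded Eisenstein derivations.
\end{abstract}

\section{Introduction}

\subsection{Galois action on the fundamental group of $E-G$ and elliptic Galois Lie algebras}

Let $E$ be an elliptic curve and $G\subset E$ a finite subgroup. The embedding $E-G\hookrightarrow E$ defines a depth filtration on the unipotent fundamental group of $E-G$. Our subject is the image of the Galois group in the symmetries of this filtered group.

For $\Gm-\mu_N$, Goncharov related the depth $m$ part of this image to modular manifolds for $\GL_m(\Z)$ \cite{G98, G01, G19}. The link is provided by the double shuffle relations. In \cite[Section 6]{G19} he proposed an elliptic version, and singled out the second shuffle relation as its key problem. We solve that problem, and use the solution to study the structure of the image.

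\paragraph{Realizations.} We work in one of two Tannakian categories, with coefficient field $F$:
\begin{enumerate}
\item Admissible variations of mixed Hodge structure on a smooth connected complex variety $B$, which may be a point. Here $F=\Q$.
\item The $l$-adic Galois representations of a number field $k$ which have a weight filtration. Here $F=\Q_l$ and $B={\rm Spec}\,k$.
\end{enumerate}
The curve $E$ is defined over $B$, and $G\subset E(B)$. After shrinking $B$ and passing to a finite cover, we assume that the finitely many base points, tangent vectors and endomorphisms used in an argument are defined over $B$.

Let $\omega$ be the fiber functor $\gr^W$, and ${\rm L}_{-w}$ the space of its tensor derivations of degree $-w$. The Lie algebras of the unipotent fundamental groups considered below are pro-objects of our category \cite{D89, H87}. We call their images under $\omega$ \emph{fundamental Lie algebras}. An element $\sigma\in{\rm L}_{-w}$ acts on all of them. A change of base point changes this action by an inner derivation, so morphisms of varieties commute with $\sigma$ up to inner derivations.

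\paragraph{The depth filtration.} Put $H=\rH_1(E,F)$. The fundamental Lie algebra $\fp$ of $E-G$ is generated by $H$ in weight $-1$ and by the loops $e_g$, $g\in G$, in weight $-2$. The only relation is $[p,q]+\sum e_g=0$, where $p,q$ is a suitable basis of $H$.

The kernel $J$ of $\fp\to H$ is the part of weight $\leq-2$. Let $J=J^1\supset J^2\supset\ldots$ be its lower central series, and $J^0=\fp$. A derivation has \emph{depth $\geq m$} if it maps $J^i$ to $J^{i+m}$ for all $i\geq 0$. An outer derivation has depth $\geq m$ if one of its representatives does.

\begin{definition}
The Galois Lie algebra $\fg(G)$ is the image of $\bigoplus_{w\geq2}{\rm L}_{-w}$ in the outer derivations of $\fp$. We denote by $\rC(G)=\bigoplus_{m\geq1}\rC_m(G)$ its associated graded for the depth filtration.
\end{definition}

The Lie algebra $\rC(G)$ is bigraded by weight and depth. As in the cyclotomic case, we add to it a central line of weight $-2$ and depth $1$. The result is denoted by $\widehat\rC(G)$, and its graded dual by $\widehat{\cal C}(G)$. We write $\Lambda^*_{(m)}$ and $\rH^*_{(m)}$ for the depth $m$ parts of the standard cochain complex and of its cohomology.

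\subsection{Modular complexes and elliptic Galois Lie algebras}

Let $\rM^*_{(m)}$ be Goncharov's modular complex of $\GL_m(\Z)$; see Section \ref{sec:dihedral}. Let ${\cal F}_m$ be the space of functions on $G^m\times H^m$ which are polynomial on $H^m$. The \emph{dihedral Lie coalgebra} of $(G,H)$ is
\[
{\cal D}(G)=\bigoplus_{m\geq1}\rM^1_{(m)}\otimes_{\GL_m(\Z)}{\cal F}_m .
\]
It is spanned by the coefficients of the series $\{g_0:\ldots:g_m\,|\,t_0,\ldots,t_m\}$, where $g_i\in G$ and $t_i\in H^*$, subject to the double shuffle relations. Its cochain complex in depth $m$ is $\rM^*_{(m)}\otimes_{\GL_m(\Z)}{\cal F}_m$.

\begin{theorem}\label{thm:A}
For any $E$ and $G$, and in each of the realizations, there is a canonical surjection of bigraded Lie coalgebras
\[
{\cal D}(G)\lra\widehat{\cal C}(G).
\]
The distribution relation \eqref{eq:dist} holds for every non-zero endomorphism $\varphi$ of $E$ such that ${\rm Ker}\,\varphi\subset G$ and $\varphi G\subset G$.
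\end{theorem}

Suppose that ${\rm End}(E)={\cal O}_K$ for an imaginary quadratic field $K$. The complex $\rM^*_{K;(m)}$ of \cite[Section 6]{G19} is defined like $\rM^*_{(m)}$, using bases of ${\cal O}_K^m$ and imposing invariance under the units.

\begin{corollary}\label{cor:A}
Let ${\cal N}\subset{\cal O}_K$ be a non-zero ideal and $G=E[{\cal N}]$. For all $m$ there are surjective maps of complexes
\[
\rM^*_{K;(m)}\otimes_{\GL_m({\cal O}_K)}{\cal F}_m\lra\Lambda^*_{(m)}\widehat{\cal C}(G).
\]
Together they form a map of dg-algebras.
\end{corollary}

Choose a generator $\zeta$ of the ${\cal O}_K$-module $G$, and restrict these maps to functions supported on the orbit of $(0,\ldots,0,\zeta)$. The stabilizer is $\Gamma_1(m;{\cal N})$, so we obtain the map from the level ${\cal N}$ modular dg-algebra requested in \cite{G19}. We add three comments.

\paragraph{1.} Depth one is the theory of elliptic polylogarithms \cite{BL}. Goncharov treated depth two in the lowest weight \cite{G05}. Malkin treated depth two in all weights, in the Hodge realization \cite{M2}. He also computed the lower depth terms of the relation, which we do not do. For the projective line he proved the second shuffle relation for correlators in every depth \cite{M1}.

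\paragraph{2.} In \cite{G19} the Lie algebra is defined using an averaged tangential base point. This can change $\rC(G)$ only by a line in weight $-2$; see Section \ref{sec:symbols}. Our generators are matrix coefficients of a different canonical representative of the outer action, one which needs no base point.

\paragraph{3.} Take the universal curve over $Y(N)$ and $G=E[N]$. Theorem \ref{thm:A} maps the modular complexes of all ranks to complexes built from variations of mixed Hodge structure on $Y(N)$. This is a depth-graded analog, for all $m$, of the Euler complexes of \cite{G05}.

\subsection{Galois Lie algebras of even level}

The image of the Galois group need not be free. For $\Gm-\mu_p$, weight two cusp forms give relations in it \cite{G01}. We show that points of order two severely restrict such relations.

A negatively graded Lie algebra has \emph{cohomological dimension $\leq r$} if its homology with trivial coefficients vanishes in degrees $>r$. For $r=1$ this means that it is free.

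Write $G=G_2\times G_{\rm odd}$, where $G_2$ is a $2$-group and $G_{\rm odd}$ has odd order. There is a homomorphism $\pi_*$ on $\rC(G)$ which keeps only the diagonal components, those of depth $m$ and weight $-2m$, and sums over the fibers of $G\to G_{\rm odd}$; see Section \ref{sec:mod2}. Let $\rC^\circ(G)$ be its kernel. If $G$ is a $2$-group, then $\rC^\circ(G)=\rC(G)$.

\begin{theorem}\label{thm:B}
i) If $G'\subset G$ has index two, the kernels of $\fg(G)\to\fg(G')$ and $\rC(G)\to\rC(G')$ are free Lie algebras.

ii) Let $\varphi$ be an endomorphism of $E$ of degree $2^r$ such that $\varphi^2$ is divisible by $2$. Suppose that ${\rm Ker}\,\varphi\subset G$ and $\varphi G\subset G$. Then $\rC^\circ(G)$ has cohomological dimension $\leq r$. If $G$ is a $2$-group, so does $\fg(G)$.
\end{theorem}

Taking $\varphi=1+i$, $\sqrt{-2}$ or $2$, we get the following.

\begin{corollary}\label{cor:B}
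Let $k\geq1$.

a) If $E$ has complex multiplication by $\Z[\varphi]$, where $\varphi=1+i$ or $\sqrt{-2}$, then $\fg(E[\varphi^k])$ and $\rC(E[\varphi^k])$ are free. In particular, the Galois Lie algebra of $E-E[2^k]$ is free, in the Hodge realization and in the $l$-adic realization for every $l$.

b) For every $E$, the Lie algebras $\fg(E[2^k])$ and $\rC(E[2^k])$ have cohomological dimension $\leq2$.
\end{corollary}

The proof also works for the multiplicative group. Let $\rC(\mu_N)$ be the cyclotomic Lie algebra of \cite{G19}.

\begin{theorem}\label{thm:Gm}
Let $N=2^kM$, where $k\geq1$ and $M$ is odd. The map $z\mapsto z^{2^k}$ induces a projection of $\rC(\mu_N)$ onto the diagonal cyclotomic Lie algebra of level $M$. Its kernel is a free Lie algebra.
\end{theorem}

For $M=1$ this recovers the theorems of Deligne for $N=2,4,8$ \cite{D10}, and of Hirose for $N=2^k$ \cite{Hi}. Corollary \ref{cor:B}a) is their elliptic analog. Those proofs use the motivic description of the generators. Ours needs no information about generators, and hence no conjecture on the $K$-theory of powers of $E$. For once-punctured CM curves see Ishii \cite{I}.

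\subsection{The universal elliptic curve and cohomology of modular manifolds}

Now let $E$ be the universal elliptic curve over a modular curve, let $G=0$, and take the Hodge realization. We omit $G$ from the notation. The group $\GL(H)$ acts on $\widehat\rC$.

For $\lambda=(a,b)$ with $a\geq b\geq0$, a subscript $\lambda$ denotes the multiplicity space of the Schur module $S_\lambda H^*$. Let $V_\lambda$ be the $\GL_m$-module of highest weight $(a,b,0,\ldots,0)$, and $\varepsilon$ the determinant.

\begin{theorem}\label{thm:C}
i) For all $m\geq2$ and all $\lambda$,
\[
\rH^m_{(m)}(\widehat{\cal C})_\lambda=\rH^{m(m-1)/2}(\GL_m(\Z),V_\lambda\otimes\varepsilon^{m-1}).
\]
ii) If $b$ is even, then
\begin{align*}
\rH^i_{(2)}(\widehat{\cal C})_\lambda&=\rH^{i-1}(\GL_2(\Z),V_\lambda\otimes\varepsilon),&& i=1,2;\\
\rH^i_{(3)}(\widehat{\cal C})_\lambda&=\rH^{i}(\GL_3(\Z),V_\lambda),&& i=1,2,3.
\end{align*}
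\end{theorem}

For $\Gm$ only the weights $(a,0,0)$ occur, and $\GL_3(\Z)$ has no cuspidal cohomology with these coefficients. Here the self-dual weights $(2b,b,0)$ occur too. This has the following consequence. Let $\fe\subset\rC$ be the Lie subalgebra generated by $\rC_1$, that is, by the leading terms of the Eisenstein derivations.

\begin{corollary}\label{cor:C}
For even $b$, a minimal presentation of $\fe$ has exactly $\dim\rH^2(\GL_3(\Z),V_\lambda)$ irreducible families of cubic relations of type $\lambda=(a,b)$. For $\lambda=(2k-4,k-2)$ this number is at least the dimension of the space of cusp forms of weight $k$ for $\SL_2(\Z)$. In particular, $\fe$ is not quadratic.
\end{corollary}

The quadratic relations were found by Pollack \cite{P}; see also \cite{BS, HM}. The cubic ones exhibited here come from symmetric squares of cusp forms. The one attached to $\Sym^2\Delta$ has weight $-36$. They hold modulo depth four, and we do not claim that they lift to exact relations between derivations.

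\paragraph{Conclusion.} Modular complexes map onto the cochain complexes of elliptic Galois Lie algebras in every rank, and for two CM curves these Lie algebras are free at all $2$-power levels. Three questions are left open. We do not determine the generators of these free Lie algebras. We do not compare $\rM^*_{K;(m)}$ with the Voronoi complex for $m>2$. Finally, the structure of $\rC(\mu_N)$ in all depths for odd $N$, which includes the Broadhurst--Kreimer conjecture \cite{B}, is not settled by our method.

\section{The main construction}

\paragraph{The key ideas.} The universal cover of $E$ turns $E-G$ into a plane with a lattice of punctures. Modulo higher depth, a Galois derivation can be made to commute with translations of this plane. The same is true for a surface $Y\subset E^2$ which has three maps to $E-G$. Translation invariance then determines the derivation on $Y$ from its three projections, and the relations in the fundamental Lie algebra of $Y$ become equations for the original derivation.

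In genus zero, this use of a configuration space leads to the pentagon equations of Drinfeld, Ihara and Enriquez \cite{E}, from which Furusho deduced the double shuffle relations \cite{F}. For configuration spaces in genus one see \cite{T, CG}. The elliptic double shuffle relations of \cite{S} refer to a different grading, by the degree in one of the generators $p,q$.

\subsection{An outline of the construction}

\begin{enumerate}
\item We attach to an element of $\rC_m(G)$ a Lie polynomial $\beta$ of degree $m$ (Section \ref{sec:symbols}). Being a Lie polynomial is the first shuffle relation.
\item We compute the depth-graded fundamental Lie algebra of $Y$, and the Galois action on it (Section \ref{sec:surface}).
\item We derive a single identity \eqref{eq:pent} for $\beta$ (Section \ref{sec:pent}).
\item Some coefficients of this identity give the second shuffle relation. Others give the embeddings into free Lie algebras used in Section \ref{sec:free}.
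\end{enumerate}
We use standard facts about free Lie algebras from \cite{R}.

\subsection{Symbols of Galois derivations}\label{sec:symbols}

\paragraph{1. Notation.} Let $R=F[G]\otimes\Sym H$. It is a Hopf algebra in which the elements $[g]$ are group-like and $H$ is primitive. We write $\sum r'\otimes r''$ for the coproduct of $r$. Let $\ff=\bigoplus\ff_m$ be the free Lie algebra on the vector space $R$, with generators $e_r$. Thus $\ff_m\subset R^{\otimes m}$.

Put $T=G\times H$. An element $a=(g,h)\in T$ gives the group-like element $[g]\exp h$ in the completion of $R$. We denote the corresponding generator by $e(a)$, and say that it \emph{lies over} $g$. In particular, $e(0)$ corresponds to $1\in R$.

The group $\GL_m(\Z)$ acts compatibly on $T^m$ and on $R^{\otimes m}=F[G^m]\otimes\Sym(H^m)$. We therefore treat $\beta\in R^{\otimes m}$ as a distribution on $T^m$. We call $\beta(a_1,\ldots,a_m)$ the coefficient of $e(a_1)\cdots e(a_m)$, and allow unimodular substitutions of the variables. The group-like elements span a dense subspace of the completion of $R$. So a formula for a homogeneous linear operator need only be checked on finite sums of words $e(a_1)\cdots e(a_m)$, where the notation has its literal meaning.

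For $\beta\in\ff$, let $\beta_a$ be its translate by $a\in T$. Define a derivation of $\ff$ by
\[
\partial_\beta\,e(a)=[e(a),\beta_a],\qquad\mbox{that is,}\qquad \partial_\beta\,e_r=\sum[e_{r'},r''\cdot\beta].
\]
It commutes with $G$ and $H$, and vanishes exactly when $\beta\in Fe(0)$. The Jacobi identity gives $[\partial_\beta,\partial_\gamma]=\partial_{\{\beta,\gamma\}}$, where
\begin{equation}\label{eq:ihara}
\{\beta,\gamma\}=\partial_\beta\gamma-\partial_\gamma\beta+[\beta,\gamma]
\end{equation}
is the Ihara bracket. The element $e(0)$ is central for this bracket.

Two operations preserve \eqref{eq:ihara}. The first is the push-forward $f_*$ along a homomorphism of pairs $f:(G,H)\to(G',H')$. The second is the restriction $\beta\mapsto\beta|_{G'}$ to a subgroup $G'\subset G$, which kills all letters not lying over $G'$.

\paragraph{2. The associated graded of $\fp$.}

\begin{lemma}\label{lem:J}
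Let $S\subset E$ be finite and non-empty, and let $J$ be the part of weight $\leq-2$ of the fundamental Lie algebra of $E-S$. Then $J$ is a free Lie algebra, and $J/J^2$ is a free $\Sym H$-module with basis $e_s$, $s\in S$.
\end{lemma}

\begin{proof}
Fix $s_0\in S$. The fundamental Lie algebra is free on $p$, $q$ and the $e_s$ with $s\neq s_0$. Apply Lazard elimination first to $p$ and then to $q$. It shows that $J$ is free on the elements $\ad_q^j\ad_p^i[p,q]$ and $\ad_q^j\ad_p^i e_s$, where $i,j\geq0$ and $s\neq s_0$. Finally, $[p,q]=-\sum_{s\in S}e_s$.
\end{proof}

For $S=G$ we get $\gr\,J=\ff$, with $H$ acting by infinitesimal translations. The $\Sym H$-module $R^{\otimes m}$ is free, and $\ff_m$ is a direct summand of it. Since $\dim H=2$, the Koszul complex gives
\begin{equation}\label{eq:van}
\rH^0(H,\ff_m)=\rH^1(H,\ff_m)=0 .
\end{equation}

\paragraph{3. Normal representatives.} We shall need the next lemma for two Lie algebras. Let $P$ be a Lie algebra graded by negative weights. Put $I=P_{\leq-2}$ and $\fh=P/I$, and define depth using the lower central series of $I$. All derivations are homogeneous of weight $\leq-2$. Call a derivation $\delta$ \emph{$m$-normal} if $\delta(P)\subset I^{m+1}$.

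\begin{lemma}\label{lem:normal}
Suppose that $\rH^0(\fh,\gr^kI)=\rH^1(\fh,\gr^kI)=0$ for all $k\geq1$. Let $m\geq1$.

a) An outer derivation has depth $\geq m$ if and only if it has an $m$-normal representative.

b) Such a representative induces a degree $m$ derivation of $\gr\,I$, called the \emph{$m$-symbol}. The symbol commutes with $\fh$ and depends only on the outer class. It vanishes if and only if the class has depth $\geq m+1$.
\end{lemma}

\begin{proof}
a) An $m$-normal derivation has depth $\geq m$ by the Leibniz rule. Conversely, a derivation $\delta$ of depth $\geq m$ induces a map $\fh\to\gr^mI$. This map is a cocycle, since $\delta[P,P]\subset\delta I\subset I^{m+1}$. So it has the form $h\mapsto[h,u]$ with $u\in I^m$, and $\delta+\ad\,u$ is $m$-normal.

b) For $h\in P$ and $v\in I^k$ we have $[\delta h,v]\in I^{m+k+1}$, so the symbol commutes with $\fh$. If $\delta$ and $\delta+\ad\,u$ are both $m$-normal, then $u\in I$ and $[P,u]\subset I^{m+1}$. The vanishing of $\rH^0$ forces $u\in I^{m+1}$, so the two symbols agree. Finally, a derivation has depth $\geq m+1$ exactly when it is $m$-normal with zero symbol.
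\end{proof}

\begin{proposition}\label{prop:symbol}
Every element of $\fg(G)$ has depth $\geq1$. Taking symbols embeds the Lie algebra $\rC(G)$ into the derivations of $\ff$, and every $m$-symbol has the form $\partial_\beta$ with $\beta\in\ff_m$.
\end{proposition}

\begin{proof}
Let $\delta$ represent the action of $\sigma\in{\rm L}_{-w}$, where $w\geq2$. With a tangential base point at $g$, the loop $e_g$ spans a pure subobject, so $\sigma$ kills it. Hence $\delta e_g=[e_g,u_g]$ for some $u_g$ of weight $-w$. By weight, $u_g\in J$ and $\delta\fp\subset J$. The $e_g$ generate $J$ as an ideal, so $\delta J\subset J^2$. This proves the first claim.

By \eqref{eq:van}, Lemma \ref{lem:normal} applies. The commutator of an $m$-normal and an $n$-normal derivation is $(m+n)$-normal, so we get an embedding of Lie algebras.

Now let $\delta$ be $m$-normal. Then $[e_0,u_0]\in J^{m+1}$. The centralizer of a free generator of $\ff$ is the line it spans. So after subtracting a multiple of $e_0$ we have $u_0\in J^m$. Let $\beta$ be its class in $\ff_m$. Translations by $G$ commute with $\delta$ up to inner derivations, and so commute with its symbol. Thus the symbol and $\partial_\beta$ both commute with $G$ and $H$, and they agree on $e(0)$. Hence they are equal.
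\end{proof}

From now on we make the identification
\[
\widehat\rC(G)=\{\beta\in\ff\ |\ \partial_\beta\in\rC(G)\}\cong\rC(G)\oplus Fe(0).
\]

\paragraph{Remark.} In the notation of the proof, $\delta+\ad\,u_0$ kills $e_0$ and has depth $\geq m$. Two representatives which kill $e_0$ differ by a multiple of $\ad\,e_0$. So in weights $<-2$ the action with a tangential base point at $0$ gives the same filtered space as the outer action. The same holds for its average over translations by $G$.

\paragraph{4. Distribution relations.} Let $\varphi$ be a non-zero endomorphism of $E$ with ${\rm Ker}\,\varphi\subset G$ and $\varphi G\subset G$. Then every $\beta\in\widehat\rC(G)$ satisfies
\begin{equation}\label{eq:dist}
\beta|_{\varphi G}\equiv\varphi_*\beta\pmod{Fe(0)}.
\end{equation}
Indeed, both the inclusion and $\varphi$ map $E-G$ to $E-\varphi G$, and both are surjective on fundamental Lie algebras. An $m$-normal representative of $\sigma$ descends along either map to an $m$-normal representative of $\sigma$. The two symbols are $\partial_{\beta|_{\varphi G}}$ and $\partial_{\varphi_*\beta}$, and they agree by Lemma \ref{lem:normal}b).

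\subsection{The surface $Y$}\label{sec:surface}

Consider the surface
\[
Y=\{(z_1,z_2)\in E^2\ |\ z_1,\ z_2,\ z_1+z_2\notin G\}.
\]
Let $p_1,p_2,p_3:Y\to E-G$ be the maps $z_1$, $z_2$, $z_1+z_2$. Let $P$ be the fundamental Lie algebra of $Y$, and put $I=P_{\leq-2}$ and $\ft=\gr\,I$.

\begin{proposition}\label{prop:t}
We have $P/I=H\oplus H$, and the following hold.

a) The maps $p_1,p_2,p_3$ identify $I/I^2$ with $R\oplus R\oplus R$. Denote the three families of generators by $x_r,y_r,z_r$. An element $(h_1,h_2)\in H\oplus H$ acts on them through $h_1$, $h_2$ and $h_1+h_2$ respectively.

b) The $y_r,z_r$ freely generate a subalgebra $\Lie(y,z)$, which is an ideal. The $x_r$ freely generate a complementary subalgebra $\Lie(x)$.

c) For all $a,b\in T$, the element $x(a)+y(b)+z(a+b)$ commutes with each of its three summands.

d) The invariants in $\ft$ of the subspaces $\{(0,h)\}$, $\{(h,0)\}$ and $\{(h,-h)\}$ are $\Lie(x)$, $\Lie(y)$ and $\Lie(z)$ respectively.

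e) $\rH^0(H\oplus H,\ft)=\rH^1(H\oplus H,\ft)=0$.
\end{proposition}

\begin{proof}
The map $p_1$ is a fibration over an aspherical base, and its fiber is $E$ with the points of $G$ and $G-z_1$ removed. Let $\fq$ be the fundamental Lie algebra of the fiber. The monodromy fixes $H$ and the classes of the punctures, so it is unipotent on $\rH_1$ of the fiber. Hence the unipotent completion of $\pi_1(Y)$ acts on that of the fiber. The latter has trivial center, so it injects into the former. Since completion is right exact and $\omega$ is exact, we get exact sequences
\[
0\lra\fq\lra P\lra\fp\lra0,\qquad 0\lra J_\fq\lra I\lra J\lra0,
\]
where $J_\fq=\fq_{\leq-2}$. In particular $P/I=H\oplus H$.

a) By Lemma \ref{lem:J}, the map $(p_2,p_3)$ restricts to an isomorphism $J_\fq/J_\fq^2\to R\oplus R$. So $J_\fq/J_\fq^2$ injects into $I/I^2$, and $p_1$ identifies the quotient with $R$. The action of $H\oplus H$ is read off from the maps $p_i$.

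b) The injectivity just proved gives $[I,J_\fq]\subset J_\fq^2$. Since $J$ is free, $I=J_\fq\rtimes J$. By induction $[J^i,J_\fq^j]\subset J_\fq^{i+j}$. Therefore $I^k=J_\fq^k\rtimes J^k$, as in \cite{FR}, and $\ft$ is an extension of $\ff$ by $\gr\,J_\fq=\Lie(y,z)$. The $x_r$ split this extension.

c) Near a point $(g,g')\in G^2$, the surface $Y$ is the complement of three lines through the origin in a ball. A product of loops around the three lines is central in the local fundamental group. This proves the claim for $a=g$ and $b=g'$. For the general case apply $\exp(h_1,h_2)$.

d) The subspace $\{(0,h)\}$ kills $\Lie(x)$. It has no invariants in $\Lie(y,z)$, which is a submodule of a free $\Sym H$-module. The other two cases follow by applying the automorphisms $(z_2,z_1)$ and $(z_1+z_2,-z_2)$ of $Y$.

e) The diagonal copy of $H$ acts on the three families through $h$, $h$ and $2h$. By b), $\ft$ is a direct summand of a free module over its symmetric algebra. So its $\rH^0$ and $\rH^1$ with coefficients in $\ft$ vanish. Now use the Hochschild--Serre spectral sequence.
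\end{proof}

Part c) describes the action of $\Lie(x)$ on $\Lie(y,z)$:
\begin{equation}\label{eq:action}
[x(a),y(b)]=[y(b),z(a+b)],\qquad [x(a),z(c)]=[z(c),y(c-a)].
\end{equation}

\begin{proposition}\label{prop:lift}
For every $\beta\in\widehat\rC_m(G)$ there is a derivation of $\ft$ which preserves $\Lie(x)$, $\Lie(y)$ and $\Lie(z)$, and acts on each of them as $\partial_\beta$.
\end{proposition}

\begin{proof}
We may assume that $\partial_\beta$ is the $m$-symbol of some $\sigma\in{\rm L}_{-w}$, where $w\geq2$. Let $\Delta$ represent the action of $\sigma$ on $P$. Each $p_i:P\to\fp$ is surjective, and $\Delta$ descends along it to a representative of $\sigma$ on $\fp$. These representatives map $J$ to $J^2$. So $\Delta I\subset I^2$ by Proposition \ref{prop:t}a). Also $\Delta P\subset I$ by weight, so $\Delta$ has depth $\geq1$.

By Proposition \ref{prop:t}e), Lemma \ref{lem:normal} applies to $P$. Suppose that $\Delta$ has been made $k$-normal, where $1\leq k\leq m$. Its $k$-symbol $\overline\Delta$ commutes with $H\oplus H$. By Proposition \ref{prop:t}d), it preserves $\Lie(x)$, $\Lie(y)$ and $\Lie(z)$. These are mapped isomorphically onto $\ff$ by $p_1$, $p_2$ and $p_3$. The three descents of $\Delta$ are $k$-normal, so $\overline\Delta$ acts on each of the three subalgebras as the $k$-symbol of $\sigma$ on $\fp$.

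If $k<m$, this symbol is zero. The three subalgebras generate $\ft$, so $\overline\Delta=0$ and we can make $\Delta$ $(k+1)$-normal. When $k=m$, the derivation $\overline\Delta$ is the one we want.
\end{proof}

\subsection{The pentagon identity and the second shuffle relation}\label{sec:pent}

For $\beta\in\ff$, denote by $\beta^x,\beta^y,\beta^z,\beta^s$ the results of replacing each $e_r$ by $x_r$, $y_r$, $z_r$ or $s_r:=y_r+z_r$. Let $F\langle y,z\rangle$ be the enveloping algebra of $\Lie(y,z)$. Define operators on it by
\[
x(a)*v=[x(a),v]+z(a)\,v,
\]
where the commutator is the derivation given by \eqref{eq:action}. Then define a linear map $A$ on words by
\[
A\bigl(e(a_1)\cdots e(a_m)\bigr)=x(a_1)*\bigl(\cdots*(x(a_m)*1)\bigr).
\]

\begin{theorem}\label{thm:pent}
For every $\beta\in\widehat\rC_m(G)$,
\begin{equation}\label{eq:pent}
\beta^s=\beta^y+A(\beta)+U,
\end{equation}
where $U$ is a combination of words in the two letters $y(0)$ and $z(0)$, each of which contains $z(0)$.
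\end{theorem}

\begin{proof}
Write ${\bf x},{\bf y},{\bf z},{\bf s}$ for $x(0),y(0),z(0),s(0)$. Apply the derivation of Proposition \ref{prop:lift} to the relation $[{\bf x},{\bf s}]=0$. Since $[[{\bf x},\beta^x],{\bf s}]=[{\bf x},[\beta^x,{\bf s}]]$, we find that ${\bf x}$ commutes with
\[
u=[\beta^x,{\bf s}]+[{\bf y},\beta^y]+[{\bf z},\beta^z]\in\Lie(y,z).
\]

\emph{Step 1: $u=[{\bf s},\beta^s]$.} Use $y_r,s_r$ as free generators. By \eqref{eq:action}, $\ad\,{\bf x}$ kills $s_r$ and sends $y_r$ to $\sum[y_{r'},s_{r''}]$.

Suppose that some word of $u$ contains a $y$-letter. Let $k$ be the largest position at which the first $y$-letter of a word occurs, and let $u'$ be the sum of the terms attaining it. Consider the part of $[{\bf x},u]$ whose first $y$-letter is at position $k+1$. It is obtained from $u'$ by replacing the $k$-th letter $y_r$ by $-\sum s_{r''}y_{r'}$. It is non-zero because the coproduct is injective. This contradicts $[{\bf x},u]=0$, so $u\in\Lie(s)$.

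The map $p_2$ is injective on $\Lie(s)$, and sends both $u$ and $[{\bf s},\beta^s]$ to $[e(0),\beta]$. This proves the claim.

\emph{Step 2: $[\beta^x,{\bf y}]=[{\bf y},A(\beta)]$.} We claim that for every $\xi\in\ff$ the element $A(\xi)$ lies in $\Lie(y,z)$, and that
\[
\xi^x*v=[\xi^x,v]+A(\xi)v,\qquad[\xi^x,{\bf y}]=[{\bf y},A(\xi)].
\]
This holds for the generators. If it holds for $\xi$ and $\eta$, taking commutators shows that both formulas hold for $[\xi,\eta]$, with
\[
A([\xi,\eta])=[\xi^x,A(\eta)]-[\eta^x,A(\xi)]+[A(\xi),A(\eta)].
\]
The same induction shows that $[\beta^x,{\bf z}]=[{\bf z},A']$ for some $A'\in\Lie(y,z)$.

\emph{Step 3.} Put $U=\beta^s-\beta^y-A(\beta)$ and $V=\beta^s-\beta^z-A'$. By Steps 1 and 2, $[{\bf y},U]+[{\bf z},V]=0$. So the tensor
\[
{\bf y}U+{\bf z}V=U{\bf y}+V{\bf z}
\]
is invariant under the cyclic shift. All its words begin with ${\bf y}$ or ${\bf z}$, so they contain no other letters. Hence the same is true of $U$. Finally, every word of $\beta^s-\beta^y$ and of $A(\beta)$ contains a $z$-letter.
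\end{proof}

For $\beta\in R^{\otimes m}$ define $\beta^\sharp\in R^{\otimes m}$ by
\[
\beta^\sharp(v_1,\ldots,v_m)=\beta(v_1,v_1+v_2,\ldots,v_1+\cdots+v_m).
\]

\begin{theorem}[The second shuffle relation]\label{thm:second}
If $\beta\in\widehat\rC_m(G)$, then $\beta^\sharp$ is a Lie polynomial.
\end{theorem}

\begin{proof}
We may assume that $m\geq2$. Fix $1\leq k\leq m$, put $a_0=0$ and $v_i=a_i-a_{i-1}$, and consider the word
\[
W=y(a_1)\cdots y(a_{k-1})\,z(a_k)\cdots z(a_m).
\]
Its coefficient in $\beta^s$ is $\beta^\sharp(v_1,\ldots,v_m)$, and its coefficient in $\beta^y$ is zero.

Let us compute its coefficient in $A(\beta)$. The derivation \eqref{eq:action} creates an adjacent pair consisting of a $y$-letter and a $z$-letter, and $W$ has at most one such pair. So the coefficient of $W$ in $x(a)*f$ vanishes unless $a=a_k-a_{k-1}$. In that case it equals
\[
f(W\mbox{ with }z(a_k)\mbox{ deleted})-f(W\mbox{ with }y(a_{k-1})\mbox{ deleted}).
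\]
For $k=1$ the second term is absent, and the first comes from multiplication by $z(a)$. A non-empty word with no $z$-letter has coefficient zero.

Now iterate. At each stage the remaining letters are $y(a_1),\ldots,y(a_i),z(a_j),\ldots,z(a_m)$, and the next argument of $\beta$ is $a_j-a_i$. Deleting $z(a_j)$ increases this difference by $v_{j+1}$. Deleting $y(a_i)$ increases it by $v_i$ and contributes a minus sign. The letter $z(a_m)$ must be deleted last. So \eqref{eq:pent} gives
\begin{equation}\label{eq:KK}
\beta^\sharp(v_1,\ldots,v_m)=(-1)^{k-1}\sum_{w}\beta^\sharp(v_k,w),
\end{equation}
where $w$ runs over the shuffles of $(v_{k-1},\ldots,v_1)$ and $(v_{k+1},\ldots,v_m)$.

A priori, $U$ could add a multiple of $1^{\otimes m}$ to \eqref{eq:KK}. However, a Lie polynomial of degree $m\geq2$ does not contain the word $e(0)^m$, and unimodular substitutions do not change the coefficient of this word. So that multiple is zero.

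Let $\theta$ be the operator sending a word to its left-normed bracket. The sum over $k$ of the right-hand sides of \eqref{eq:KK} is $\theta(\beta^\sharp)(v_1,\ldots,v_m)$. Hence $\beta^\sharp=\theta(\beta^\sharp)/m$ is a Lie polynomial.
\end{proof}

\subsection{Dihedral Lie coalgebras. Proof of Theorem \ref{thm:A}}\label{sec:dihedral}

\paragraph{1. The modular complex.} We recall the definition from \cite{G98} and \cite[Section 2]{G01}. The group $\rM^1_{(m)}$ is generated by symbols $\langle u_0:\ldots:u_m\rangle$. Here the $u_i\in\Z^m$ are taken up to a common translation, and the differences $v_i=u_i-u_{i-1}$ form a basis. We impose the shuffle relations in $u_1,\ldots,u_m$ and the shuffle relations in $v_1,\ldots,v_m$. For $m=1$ we impose $\langle u_0:u_1\rangle=\langle u_1:u_0\rangle$.

These relations imply that the symbol is cyclically invariant, and that reversal multiplies it by $(-1)^{m+1}$ \cite[Theorem 2.7]{G01}. In particular, it does not matter whether the first point is singled out, as here, or the last, as in \cite{G01}.

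The group $\rM^k_{(m)}$ is spanned by exterior products of $k$ such symbols, taken over decompositions of $\Z^m$ into $k$ summands. The differential is
\begin{equation}\label{eq:diff}
\partial\langle u_0:\ldots:u_m\rangle={\rm Cycle}_{m+1}\sum_{k=1}^{m-1}\langle u_0:\ldots:u_k\rangle\wedge\langle u_{k+1}:\ldots:u_m:u_0\rangle ,
\end{equation}
where ${\rm Cycle}_{m+1}$ is the sum over cyclic shifts of the indices. It is well defined and $\partial^2=0$ \cite[Theorem 2.8]{G01}.

\paragraph{2. The dual Lie algebra.} The graded dual of ${\cal F}_m$ is $R^{\otimes m}$. A tensor satisfies the shuffle relations if and only if it is a Lie polynomial. Since $\GL_m(\Z)$ acts simply transitively on bases, the graded dual of ${\cal D}(G)$ in depth $m\geq2$ is
\[
\rD_m(G)=\{\beta\in\ff_m\ |\ \beta^\sharp\in\ff_m\}.
\]
In depth one, $\rD_1(G)$ consists of the elements of $R$ which are invariant under $a\mapsto-a$.

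Put $\beta(a_0:\ldots:a_m)=\beta(a_1-a_0,\ldots,a_m-a_0)$. For $\beta\in\rD_m(G)$ this expression is cyclically invariant.

\begin{lemma}\label{lem:bracket}
The bracket on $\rD(G)$ dual to \eqref{eq:diff} is the Ihara bracket \eqref{eq:ihara}.
\end{lemma}

\begin{proof}
Let $\beta\in\rD_k(G)$, $\gamma\in\rD_l(G)$ and $m=k+l$. With indices taken modulo $m+1$, put
\[
B_i=\beta(a_i:\ldots:a_{i+k})\,\gamma(a_{i+k+1}:\ldots:a_{i+m}:a_i).
\]
Let $B_i'$ be the same expression with $(\beta,k)$ and $(\gamma,l)$ interchanged. By cyclic invariance, the coefficients of $e(a_1)\cdots e(a_m)$ in $\partial_\beta\gamma$, $\partial_\gamma\beta$ and $[\beta,\gamma]$ are, respectively,
\[
\sum_{i=1}^{l}B_i-\sum_{i=k+1}^{m}B'_i,\qquad\sum_{i=1}^{k}B'_i-\sum_{i=l+1}^{m}B_i,\qquad B_0-B_0'.
\]
So its coefficient in $\{\beta,\gamma\}$ is $\sum_{i=0}^m(B_i-B_i')$. This is the value of $\beta\wedge\gamma$ on \eqref{eq:diff}.
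\end{proof}

\paragraph{3. Proof of Theorem \ref{thm:A} and Corollary \ref{cor:A}.} For $m\geq2$ we have $\widehat\rC_m(G)\subset\rD_m(G)$, by Proposition \ref{prop:symbol} and Theorem \ref{thm:second}.

If $\varphi$ is an automorphism of $E$ preserving $G$, the two sides of \eqref{eq:dist} have the same coefficient of $e(0)$, so $\varphi_*\beta=\beta$. Taking $\varphi=-1$ gives the inclusion for $m=1$.

By Lemma \ref{lem:bracket}, $\widehat\rC(G)$ is a Lie subalgebra of $\rD(G)$. Dualizing, we get Theorem \ref{thm:A}.

In the CM case, $\widehat\rC(G)$ lies in the subalgebra of ${\cal O}_K^*$-invariants of $\rD(G)$. The cochain complex of this subalgebra in depth $m$ is $\rM^*_{K;(m)}\otimes_{\GL_m({\cal O}_K)}{\cal F}_m$. This proves Corollary \ref{cor:A}. \qed

\section{Subgroups of index two and free Lie algebras}\label{sec:free}

\subsection{Reduction to one coset}

Let $G''\subset G'\subset G$ be subgroups with $[G':G'']=2$. For $\beta\in\ff$, let $\beta^-$ be the result of killing all letters which do not lie over the coset $G'-G''$.

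Define an algebra homomorphism $\rho$ from $F\langle y,z\rangle$ to the tensor algebra of $R$ as follows. It sends $y(a)$ to $e(a)$ if $a$ lies over $G''$, sends $z(a)$ to $e(a)$ if $a$ lies over $G'-G''$, and kills all other letters.

\begin{lemma}\label{lem:coset}
For $\beta,\gamma\in\widehat\rC(G)$,
\begin{align}
\beta|_{G'}&=\beta|_{G''}+\rho A(\beta^-),\label{eq:coset1}\\
\{\beta,\gamma\}^-&=[\beta^-,\gamma^-]+\partial_{\beta|_{G''}}\gamma^--\partial_{\gamma|_{G''}}\beta^-.\label{eq:coset2}
\end{align}
\end{lemma}

\begin{proof}
Apply $\rho$ to \eqref{eq:pent}. It kills $z(0)$, and hence $U$. We get $\beta|_{G'}=\beta|_{G''}+\rho A(\beta)$.

Let $W$ be a word not killed by $\rho$. Its coefficient in $x(a)*f$ is a signed sum of coefficients in $f$ of words obtained from $W$ by deleting one letter. It vanishes unless $a=c-b$, where $z(c)$ occurs in $W$, and either $y(b)$ occurs in $W$ or $b=0$. Such an $a$ lies over $G'-G''$. By induction on the length, $\rho A(\beta)=\rho A(\beta^-)$. This proves \eqref{eq:coset1}.

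A word of $\partial_\beta\gamma$ is obtained from a word of $\gamma$ by inserting $e(a+b_1)\cdots e(a+b_k)$ next to a letter $e(a)$, where $e(b_1)\cdots e(b_k)$ is a word of $\beta$. All its letters lie over $G'-G''$ exactly when those of the word of $\gamma$ do and all the $b_i$ lie over $G''$. This proves \eqref{eq:coset2}.
\end{proof}

Formula \eqref{eq:coset1} is an elliptic counterpart of rewriting a multiple polylogarithm as an iterated integral in one chosen variable; compare \cite{CRR}.

\paragraph{Proof of Theorem \ref{thm:B}i).} Apply Lemma \ref{lem:coset} to the pair $G'\subset G$. The kernel of $\rC(G)\to\rC(G')$ is identified with $\{\beta\in\widehat\rC(G)\ |\ \beta|_{G'}=0\}$. On this subalgebra the map $\beta\mapsto\beta^-$ is injective by \eqref{eq:coset1}. By \eqref{eq:coset2} it takes the Ihara bracket to the ordinary bracket of $\ff$.

The Shirshov--Witt theorem says that a subalgebra of a free Lie algebra over any field is free. So our kernel is free.

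The associated graded of the kernel of $\fg(G)\to\fg(G')$ is a subalgebra of it, and is therefore free too. A filtered Lie algebra has no more homology than its associated graded, so the kernel of $\fg(G)\to\fg(G')$ is free. \qed

\subsection{Reduction modulo two. Proof of Theorem \ref{thm:B}ii)}\label{sec:mod2}

We shall degenerate the Lie algebra so that the right-hand side of \eqref{eq:dist} disappears. Using the distribution relation modulo $2$ in this way is Deligne's idea \cite{D10}; he applies it to the depth one generators. Reducing all solutions of a pentagon equation modulo $2$ and passing to leading terms is also the strategy of the recent proof of the Deligne--Drinfeld conjecture \cite{O, W}.

\paragraph{1. The Lie algebra $\rC^\circ(G)$.} Let $\pi:(G,H)\to(G_{\rm odd},0)$ be the projection. By definition, $\rC^\circ(G)$ consists of the classes of those $\beta\in\widehat\rC(G)$ for which $\pi_*\beta\in Fe(0)$. If $G_{\rm odd}=0$, this condition always holds, because the free Lie algebra on $e(0)$ is $Fe(0)$.

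The kernel of $\varphi$ is a $2$-group, so $\varphi$ is invertible on $G_{\rm odd}$, and $\varphi G=\varphi G_2\times G_{\rm odd}$. By \eqref{eq:dist}, the condition $\pi_*\beta\in Fe(0)$ is equivalent to $\pi_*(\beta|_{\varphi G})\in Fe(0)$. Subtracting a multiple of $e(0)$, we identify $\rC^\circ(G)$ with the Lie subalgebra
\[
{\cal K}=\{\beta\in\widehat\rC(G)\ |\ \pi_*(\beta|_{\varphi G})=0\}.
\]

\paragraph{2. The lattice.} Homology commutes with extension of scalars, so we may assume that $\varphi$ is diagonalizable on $H$. Extend the $2$-adic valuation of $\Q$ to $F$. This is possible for any field of characteristic zero, including $\Q_l$. Let $O$ be the valuation ring, $\fm$ its maximal ideal, and $\kappa=O/\fm$.

The square of an eigenvalue of $\varphi$ is twice an algebraic integer, so the eigenvalues lie in $\fm$. Let $H_O$ be the $O$-span of an eigenbasis, and put $R_O=O[G]\otimes\Sym H_O$. Let $\ff_O$ be the free Lie algebra on $R_O$. It is a direct summand of the tensor algebra.

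The Ihara bracket and the map $\rho A$ are built from the product, coproduct and antipode of $R$, and from projections to cosets. So they are defined over $O$.

Put $L={\cal K}\cap\ff_O$. A finitely generated torsion-free module over a valuation ring is free. So in each bidegree $L$ is a free direct summand of $\ff_O$. Thus $L\otimes F={\cal K}$, and $\overline L=L\otimes\kappa$ embeds into the free Lie algebra on $\overline R=R_O\otimes\kappa$. The identities \eqref{eq:dist}, \eqref{eq:coset1} and \eqref{eq:coset2} hold in $\overline L$.

\paragraph{3. The filtration.} Let $\Fil^n\overline R$ be the ideal generated by the products
\[
h_1\cdots h_k\,([g_1]-1)\cdots([g_l]-1),\qquad h_i\in H_O,\quad g_i\in\varphi^{j_i}G_2,\quad j_i\geq1,\quad k+\sum j_i\geq n.
\]
Give the tensor powers of $\overline R$ the product filtration. It has the following properties.
\begin{itemize}
\item It is finite in each weight. Indeed, $\varphi$ is nilpotent on $G_2$, and the augmentation ideal of $\kappa[G_2]$ is nilpotent.
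\item The product, coproduct and antipode preserve it. For the coproduct, use the formula $[g]\otimes[g]-1\otimes1=([g]-1)\otimes[g]+1\otimes([g]-1)$.
\item The projections to cosets of any subgroup containing $\varphi G$ preserve it, since the displayed products lie over $\varphi G$.
\item We have $\varphi_*\Fil^n\subset\Fil^{n+1}$ for $n\geq1$. Indeed, $\varphi_*$ kills the $h_i$ modulo $\fm$ and raises each $j_i$ by one.
\item We have $\gr^0\overline R=\kappa[G/\varphi G_2]$.
\end{itemize}

Let $\fl=\gr\,\overline L$ for the induced filtration. It is a Lie algebra, and as a vector space it lies in the free Lie algebra on $\gr\,\overline R$. The identities \eqref{eq:coset1} and \eqref{eq:coset2} pass to $\fl$ whenever $G''\supset\varphi G$.

\begin{lemma}\label{lem:lead}
Every element of $\fl$ has zero restriction to $\varphi G$.
\end{lemma}

\begin{proof}
Let $\beta\in\overline L\cap\Fil^n$. We must show that $\beta|_{\varphi G}\in\Fil^{n+1}$.

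Suppose that $n=0$. Since $\varphi G/\varphi G_2=G_{\rm odd}$, the image of $\beta|_{\varphi G}$ in $\gr^0$ is $\pi_*(\beta|_{\varphi G})$. This vanishes by the definition of ${\cal K}$.

Suppose that $n\geq1$. By \eqref{eq:dist}, $\beta|_{\varphi G}=\varphi_*\beta+c\,e(0)$ for some $c\in\kappa$. Reducing modulo $\Fil^1$ gives $c=0$. So $\beta|_{\varphi G}=\varphi_*\beta\in\Fil^{n+1}$.
\end{proof}

\paragraph{4. End of the proof.} Since ${\rm Ker}\,\varphi\subset G$, the subgroup $\varphi G$ has index $2^r$. Choose a chain
\[
G=G^{(0)}\supset G^{(1)}\supset\ldots\supset G^{(r)}=\varphi G
\]
in which each step has index two. Let $\fl_i\subset\fl$ be the ideal of elements with zero restriction to $G^{(i)}$. By Lemma \ref{lem:lead},
\[
0=\fl_0\subset\fl_1\subset\ldots\subset\fl_r=\fl.
\]

Consider the pair $G^{(i)}\subset G^{(i-1)}$. By \eqref{eq:coset2}, the map $\beta\mapsto\beta^-$ is a homomorphism from $\fl_i$ to the free Lie algebra on $\gr\,\overline R$ with its ordinary bracket. By \eqref{eq:coset1}, its kernel is $\fl_{i-1}$. So each $\fl_i/\fl_{i-1}$ is free, by the Shirshov--Witt theorem.

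A free Lie algebra has no homology above degree one with any coefficients. The Hochschild--Serre spectral sequence therefore gives $\rH_j(\fl,\kappa)=0$ for $j>r$.

In each bidegree, the standard chain complex of $L$ is a finite complex of free $O$-modules of finite rank. Hence in each bidegree
\[
\dim_F\rH_j({\cal K},F)\leq\dim_\kappa\rH_j(\overline L,\kappa)\leq\dim_\kappa\rH_j(\fl,\kappa).
\]
So $\rC^\circ(G)$ has cohomological dimension $\leq r$. If $G$ is a $2$-group, then $\rC^\circ(G)$ is the associated graded of $\fg(G)$, and the same bound holds for $\fg(G)$. \qed

\section{Applications}

In this section $E$ is the universal elliptic curve over a modular curve, and $G=0$.

\paragraph{Depth one.} The Galois group of the pure objects normalizes $\fg$, and its image in $\GL(H)$ contains $\SL(H)$. So $\widehat\rC\subset\ff$ is stable under $\SL(H)$. It is bigraded, so it is stable under the action of $\GL(H)$ on $\ff$ induced by the action on $R$. In depth $m$ this action differs from the geometric one by $\det^m$.

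The graded Lie algebra of the monodromy contains the Eisenstein derivations $\epsilon_{2k+2}$ for $k\geq1$ \cite{H16, HM}. They satisfy
\[
\epsilon_{2k+2}(p)=\ad_p^{2k+2}q,\qquad\epsilon_{2k+2}[p,q]=0.
\]
Put $u=\ad_p^{2k}e_0$. Then $\epsilon_{2k+2}-\ad\,u$ kills $p$ and sends $e_0$ to $[e_0,u]$. A cocycle $H\to\ff_1$ which vanishes on $p$ is zero, so this derivation is $1$-normal. Its symbol corresponds to $p^{2k}\in R$. Therefore
\begin{equation}\label{eq:depth1}
\widehat\rC_1=\bigoplus_{k\geq0}\Sym^{2k}H=\rD_1 .
\end{equation}

\paragraph{Cohomology of the modular complexes.} For a rational $\GL_m$-module $V$ we have
\begin{equation}\label{eq:gon}
\rH^i\bigl(\rM^*_{(m)}\otimes_{\GL_m(\Z)}V\bigr)=
\begin{cases}
\rH^{i-1}(\GL_2(\Z),V\otimes\varepsilon)& m=2,\ i=1,2,\\
\rH^{i}(\GL_3(\Z),V)& m=3,\ i=1,2,3,\\
\rH^{m(m-1)/2}(\GL_m(\Z),V\otimes\varepsilon^{m-1})& i=m\geq2.
\end{cases}
\end{equation}
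The first two cases are due to Goncharov \cite{G98, G01}. The last is Bykovskii's presentation of the Steinberg module \cite{By} combined with Borel--Serre duality. All three are stated in \cite[Section 1.3]{G19}.

By the Cauchy formula, ${\cal F}_m=\bigoplus_\lambda V_\lambda\otimes S_\lambda H^*$. So $\rH^i_{(m)}({\cal D})_\lambda$ is given by \eqref{eq:gon} with $V=V_\lambda$.

\paragraph{Proof of Theorem \ref{thm:C}.} i) By Theorem \ref{thm:A}, the map $\Lambda^*_{(m)}{\cal D}\to\Lambda^*_{(m)}\widehat{\cal C}$ is surjective. By \eqref{eq:depth1} it is an isomorphism in the top degree $m$. So it is an isomorphism on $\rH^m$.

ii) We have inclusions of Lie algebras
\begin{equation}\label{eq:three}
\fe\oplus Fe(0)\subset\widehat\rC\subset\rD,
\end{equation}
and they are equalities in depth one.

The abelianization of $\rD$ in depth two is dual to the sum of the spaces $\rH^0(\GL_2(\Z),V_\lambda\otimes\varepsilon)\otimes S_\lambda H^*$. These vanish unless $\lambda=(j,j)$ with $j$ odd. So $\rD_2=\fe_2\oplus Z$, where $Z$ is a sum of odd powers of $\det H$.

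In depth three the abelianization vanishes, because $\rH^1(\GL_3(\Z),V_\lambda)=0$ \cite[Section 16]{BMS}. So $\rD_3=\fe_3+\{\rD_1,Z\}$.

The module $\rD_1\otimes Z$ contains only the types $(j+2k,j)$ with $j$ odd. Hence for even $b$ the three Lie algebras in \eqref{eq:three} have the same cochain complexes of type $\lambda$ in depths two and three. It remains to apply \eqref{eq:gon}. \qed

\paragraph{Proof of Corollary \ref{cor:C}.} The cubic relations in a minimal presentation of $\fe$ are dual to $\rH^2_{(3)}(\fe)$. Since $\fe$ is generated in depth one, $\rH^1_{(2)}(\fe)=0$. The K\"unneth formula and the preceding proof give
\[
\rH^2_{(3)}(\fe)_\lambda=\rH^2_{(3)}(\fe\oplus Fe(0))_\lambda=\rH^2(\GL_3(\Z),V_\lambda).
\]
The symmetric square lifts \cite{GJ} of the normalized cuspidal eigenforms of weight $k$ and level one give independent cuspidal classes in $\rH^2$ and in $\rH^3$ of $\SL_3(\Z)$, with coefficients in $V_{(2k-4,k-2)}$; see \cite{AS, AP}. For even $k$ the matrix $-1$ acts trivially on this module, so these are classes for $\GL_3(\Z)$. For odd $k$ there are no cusp forms. \qed

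\section{Generalizations}

We replace $E$ by $\Gm$ and $G$ by $\mu_N$, and prove Theorem \ref{thm:Gm}. We may use the Hodge realization, which has the same Galois image as the motivic one \cite{DG}.

Now $H$ is the line of weight $-2$ spanned by the loop around $0$, and $\fp$ is free on $H$ and the $e_g$. Define $J$ and $I$ as the kernels of the maps to the fundamental Lie algebras of $\Gm$ and $\Gm^2$. Lemma \ref{lem:J} holds by Lazard elimination. Parts a)--d) of Proposition \ref{prop:t} hold with the same proofs for
\[
Y=\{(z_1,z_2)\in\Gm^2\ |\ z_1,\ z_2,\ z_1z_2\notin\mu_N\}.
\]

The vanishing of $\rH^1$ fails, since $\dim H=1$. It was used only to produce normal representatives, and these are now supplied by base points.

Take the tangential base point $\partial/\partial z$ at $0$. Then $\sigma$ kills $H$ and acts on $J=\ff$ by a derivation $\partial_\beta$ \cite[Section 5]{DG}. The cyclotomic Lie algebra is spanned by the lowest depth components of these derivations.

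On $Y$ take the tangential base point $(\partial/\partial z_1,\partial/\partial z_2)$ at the origin. Each $p_i$ sends it to $\partial/\partial z$. The loops around the two axes span a subobject $F(1)^2$ complementary to $I$, and $\sigma$ kills it. So the action of $\sigma$ on $P$ is $k$-normal as soon as it maps $I$ into $I^{k+1}$. The proof of Proposition \ref{prop:lift} therefore applies with no inner corrections.

Finally, \eqref{eq:dist} holds for $\varphi(z)=z^2$ when $N$ is even, because both $\varphi$ and the inclusion respect the tangential base point.

Sections \ref{sec:pent} and \ref{sec:free} use nothing beyond these facts. The endomorphism $\varphi$ has degree two and acts on $H$ by $2$. So Theorem \ref{thm:B}ii) holds with $r=1$, and $\rC^\circ(\mu_N)$ is free. The map $\pi_*$ differs from the projection in Theorem \ref{thm:Gm} by an automorphism of $\mu_M$, so they have the same kernel. Theorem \ref{thm:Gm} is proved. \qed

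\begin{thebibliography}{CRR}

\bibitem[AP]{AP} A. Ash, D. Pollack, \emph{Everywhere unramified automorphic cohomology for $\SL_3(\Z)$}, Int. J. Number Theory 4 (2008).

\bibitem[AS]{AS} A. Ash, G. Stevens, \emph{Cohomology of arithmetic groups and congruences between systems of Hecke eigenvalues}, J. reine angew. Math. 365 (1986).

\bibitem[BMS]{BMS} H. Bass, J. Milnor, J.-P. Serre, \emph{Solution of the congruence subgroup problem for $\SL_n$ $(n\geq3)$ and ${\rm Sp}_{2n}$ $(n\geq2)$}, Publ. Math. IHES 33 (1967).

\bibitem[BS]{BS} S. Baumard, L. Schneps, \emph{On the derivation representation of the fundamental Lie algebra of mixed elliptic motives}, arXiv:1510.05549.

\bibitem[BL]{BL} A. Beilinson, A. Levin, \emph{The elliptic polylogarithm}, in: Motives, Proc. Sympos. Pure Math. 55, Part 2 (1994).

\bibitem[B]{B} F. Brown, \emph{Depth-graded motivic multiple zeta values}, Compos. Math. 157 (2021).

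\bibitem[By]{By} V. Bykovskii, \emph{Generating elements of the annihilating ideal for modular symbols}, Funct. Anal. Appl. 37 (2003).

\bibitem[CG]{CG} D. Calaque, M. Gonzalez, \emph{On the universal ellipsitomic KZB connection}, Selecta Math. 26 (2020).

\bibitem[CRR]{CRR} S. Charlton, D. Radchenko, D. Rudenko, \emph{Multiple polylogarithms and the Steinberg module}, preprint (2025).

\bibitem[D89]{D89} P. Deligne, \emph{Le groupe fondamental de la droite projective moins trois points}, in: Galois groups over $\Q$, MSRI Publ. 16 (1989).

\bibitem[D10]{D10} P. Deligne, \emph{Le groupe fondamental unipotent motivique de $\Gm-\mu_N$, pour $N=2,3,4,6$ ou $8$}, Publ. Math. IHES 112 (2010).

\bibitem[DG]{DG} P. Deligne, A. Goncharov, \emph{Groupes fondamentaux motiviques de Tate mixte}, Ann. Sci. ENS 38 (2005).

\bibitem[E]{E} B. Enriquez, \emph{Quasi-reflection algebras and cyclotomic associators}, Selecta Math. 13 (2007).

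\bibitem[FR]{FR} M. Falk, R. Randell, \emph{The lower central series of a fiber-type arrangement}, Invent. Math. 82 (1985).

\bibitem[F]{F} H. Furusho, \emph{Geometric interpretation of double shuffle relation for multiple $L$-values}, arXiv:1012.4911.

\bibitem[G98]{G98} A. Goncharov, \emph{Multiple polylogarithms, cyclotomy and modular complexes}, Math. Res. Lett. 5 (1998).

\bibitem[G01]{G01} A. Goncharov, \emph{The dihedral Lie algebras and Galois symmetries of $\pi_1^{(l)}(\mathbb P^1-(\{0,\infty\}\cup\mu_N))$}, Duke Math. J. 110 (2001).

\bibitem[G08]{G05} A. Goncharov, \emph{Euler complexes and geometry of modular varieties}, Geom. Funct. Anal. 17 (2008).

\bibitem[G19]{G19} A. Goncharov, \emph{Motivic fundamental group of $\Gm-\mu_N$ and modular manifolds}, arXiv:1910.10321.

\bibitem[H87]{H87} R. Hain, \emph{The de Rham homotopy theory of complex algebraic varieties I, II}, K-Theory 1 (1987).

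\bibitem[H16]{H16} R. Hain, \emph{The Hodge--de Rham theory of modular groups}, in: Recent advances in Hodge theory, Cambridge Univ. Press (2016).

\bibitem[HM]{HM} R. Hain, M. Matsumoto, \emph{Universal mixed elliptic motives}, J. Inst. Math. Jussieu 19 (2020).

\bibitem[Hi]{Hi} M. Hirose, \emph{Mixed Tate motives and cyclotomic multiple zeta values of level $2^n$ or $3^n$}, preprint (2024).

\bibitem[I]{I} S. Ishii, \emph{On graded Lie algebras associated to once-punctured elliptic curves with complex multiplication}, arXiv:2602.00615.

\bibitem[M1]{M1} N. Malkin, \emph{Shuffle relations for Hodge and motivic correlators}, arXiv:2003.06521.

\bibitem[M2]{M2} N. Malkin, \emph{Motivic fundamental groups of CM elliptic curves and geometry of Bianchi hyperbolic threefolds}, arXiv:2010.07238.

\bibitem[O]{O} OpenAI, \emph{The Deligne--Drinfeld conjecture}, preprint (2026), github.com/openai/math.

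\bibitem[P]{P} A. Pollack, \emph{Relations between derivations arising from modular forms}, senior thesis, Duke University (2009).

\bibitem[R]{R} C. Reutenauer, \emph{Free Lie algebras}, Oxford Univ. Press (1993).

\bibitem[S]{S} L. Schneps, \emph{Elliptic double shuffle, Grothendieck--Teichm\"uller and mould theory}, Ann. Math. Qu\'ebec 44 (2020).

\bibitem[T]{T} H. Tsunogai, \emph{The stable derivation algebras for higher genera}, Israel J. Math. 136 (2003).

\bibitem[W]{W} T. Willwacher, \emph{The Deligne--Drinfeld conjecture after OpenAI}, arXiv:2610.15592.

\end{thebibliography}

\end{document}
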